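\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Otil}{\tilde{O}}
\newcommand{\cost}{\operatorname{cost}}

\title{Fully Dynamic Effective Resistances in Subpolynomial Time\\ via Vertex Sparsifiers with Small Interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that effective resistances in a weighted undirected graph can be maintained under edge insertions and deletions in subpolynomial time. Our results are as follows.

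(1) A randomized algorithm that $(1+\eps)$-approximates the effective resistance of any queried pair, against an oblivious adversary, in worst-case time $\exp(O(\log^{2/3}n\cdot\log^{1/3}(\eps^{-1}\log n)))$ per update or query. The best previous bound was $n^{2/3+o(1)}$ amortized, due to Chen, Goranci, Henzinger, Peng and Saranurak [FOCS'20].

(2) A dynamic $(1+\eps)$ spectral vertex sparsifier that, after almost-linear preprocessing, spends $n^{o(1)}$ expected time per operation and has expected size $(t+1)n^{o(1)}$ after $t$ operations.

(3) The time in (1) is $n^{o(1)}$ for every $\eps=n^{-o(1)}$. Under the OMv conjecture, this cannot be extended to $\eps=n^{-\delta}$ for any constant $\delta>0$.

The main tool shrinks a graph by a factor of about $k$ while passing only polylogarithmically many operations to the smaller graph per update. It combines random-walk Schur complements with weak stars placed on expanders, and chooses the retained vertices by multiplicative weights.
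\end{abstract}

\section{Introduction}

In a static graph, near-linear preprocessing suffices to estimate the effective resistance between any two vertices in polylogarithmic time~\cite{SS11}. When edges are inserted and deleted, all known algorithms for general graphs need polynomial time per operation. Durfee, Gao, Goranci and Peng~\cite{DGGP19} gave the first sublinear bound by maintaining a Schur complement through random walks. Chen, Goranci, Henzinger, Peng and Saranurak~\cite{CGHPS20} applied this construction recursively and obtained $n^{2/3+o(1)}$ amortized time against an oblivious adversary. They also pointed to the possibility that flow-related quantities can be maintained to accuracy $1+\eps$ in subpolynomial time. Their exponent $2/3$ is still reported as the best known in recent work~\cite{GKPZZ26,PSYZ26}.

We confirm this possibility for effective resistances. For graphs with polynomially bounded weights, we prove the following.

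\begin{enumerate}
\item Fully dynamic all-pairs effective resistance: a $(1+\eps)$-approximation against an oblivious adversary with \emph{worst-case} update and query time
\[
\exp\Big(O\big(\log^{2/3}n\cdot\log^{1/3}(\eps^{-1}\log n)\big)\Big)
\]
(Theorem~\ref{thm:main}). In particular, the time is $n^{\delta}(\eps^{-1}\log n)^{O(1/\delta^2)}$ for every constant $\delta>0$.
\item A fully dynamic spectral vertex sparsifier whose expected size is almost linear in the number of operations performed, however large the graph is (Corollary~\ref{cor:sparsifier}).
\item Against an adaptive adversary: amortized time $m^{1/2}n^{o(1)}$ for constant $\eps$, on graphs with at most $m$ edges (Corollary~\ref{cor:adaptive}).
\item Under the OMv conjecture, accuracy $n^{-\delta}$ requires time $n^{\Omega(\delta)}$ (Proposition~\ref{prop:hard}). So the first result covers the whole range of $\eps$ in which subpolynomial time is possible.
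\end{enumerate}

The first two items are the main contribution. The third follows from a reduction of Beimel et al.~\cite{BKMNSS22}, and the fourth is a padded version of an argument from~\cite{GHP18}. We do not obtain polylogarithmic time, nor subpolynomial time against an adaptive adversary, and we leave both open.

\subsection{Related work}

\paragraph{Dynamic effective resistances.}
Faster algorithms were known for restricted inputs. Goranci, Henzinger and Peng~\cite{GHP18} achieve $\Otil(\sqrt n/\eps^2)$ time on graphs with $\sqrt n$-separators. Peng, Sachdeva, Yang and Zhao~\cite{PSYZ26} achieve polylogarithmic time on unweighted graphs that remain expanders. For partially dynamic graphs, Goranci et al.~\cite{GKPZZ26} obtain $\Otil_\eps(n^2)$ total update time. On general fully dynamic graphs, a worst-case bound of $n^{6/7+o(1)}$ is known for a fixed pair~\cite{BBPNSSS22}, and an amortized bound of $n^{3/4+o(1)}$ is known against an adaptive adversary~\cite{BKMNSS22}.

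\paragraph{Hierarchies with low recourse.}
Dynamic hierarchies with subpolynomial or arbitrarily small polynomial update time exist for cuts~\cite{GRST21,GHKMZ26} and distances~\cite{KMP24}. These lose far more than a factor $1+\eps$ per level. Our use of two nested recursions is similar in spirit to~\cite{KMP24}.

\paragraph{Ideas used here.}
We take the recursive framework from~\cite{CGHPS20}, together with the step of retaining frequently visited vertices. Sampling a Schur complement by walks to random terminals, and simulating a walk one new vertex at a time, are from~\cite{DGGP19}. Sparsifying through layers of expanders goes back to Spielman and Teng~\cite{ST11}. Building a distribution over sparsifiers by multiplicative weights follows R\"acke~\cite{Rac08} and Madry~\cite{Mad10}. The passage from expected to worst-case time follows Bernstein, Forster and Henzinger~\cite{BFH19}.

\subsection{Technical Overview}

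One level of the hierarchy in~\cite{CGHPS20} shrinks the graph by a factor $k$ and turns each update into $k^{\Theta(1)}$ updates of the smaller graph. Over all levels, the blow-up is polynomial in $n$.

\paragraph{Interfaces.}
We split the sparsifier into two parts. The graph $H$ is built once and afterwards only loses edges and gains terminals. The graph $N$ starts empty and receives all new edges. We recurse only on $H$, so $N$ may change by $k^{O(1)}$ edges per operation. What must grow slowly is the \emph{interface}: the edges deleted from $H$ and the vertices at which $N$ attaches to $H$. If it grows by a polylogarithmic amount per operation, recursion on $H$ yields a vertex sparsifier with very large reduction factor and small recourse. A second recursion then gives the algorithm.

\paragraph{Shifting edges to centers.}
Let $C$ be the set of retained vertices. A new terminal $u$ is joined by sampled walks to $k^{O(1)}$ vertices of $C$, too many for the interface. We decompose the sampled graph on $C$ into expanders and give each expander a center, joined to its vertices by weak edges. These stars barely change the energy. They do, however, let us move a small amount of edge weight from any vertex to the center at little cost. A vertex joins the interface only when it has used up its allowance.

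\paragraph{Anchors.}
The neighbors of $u$ may lie in many expanders. We run one more walk from $u$, ending at an \emph{anchor} $a_u\in C$, and use only the $O(\log^2 n)$ expanders that contain $a_u$. A walk from a neighbor $b$ to $u$, followed by the anchor walk, is again a walk of the kind that defines the Schur complement. Hence the expanders cover the pair $(b,a_u)$ about as well as they cover a typical edge.

\paragraph{Balancing the load.}
Some vertices are still expensive to make terminals. But if $C$ contains a sample from a distribution $\pi$, then each walk passes little $\pi$-measure, and the $\pi$-average cost is polylogarithmic. Multiplicative weights turns this into a random choice of $C$ for which every fixed operation is cheap in expectation.

\section{Fully-Dynamic Algorithms via Small Interfaces}\label{sec:meta}

Throughout, $n$ is the number of vertices of the input graph and is assumed large. Graphs are undirected, may have parallel edges, and have at most $n^2$ edges, with conductances $w_e\in[n^{-O(1)},n^{O(1)}]$. We write $V(G)$ for the set of endpoints of edges of $G$ and regard every other vertex as isolated. Arithmetic operations and drawing a uniform real take unit time.

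``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for any prescribed constant $c$. This constant and the exponent of the weight range affect only constant factors. If a routine exceeds a size or time bound that is claimed w.h.p., we stop it, and the enclosing structure outputs empty graphs. Such bounds therefore hold unconditionally, and only correctness can fail.

Let $\En_G(x)=\sum_{e=uv}w_e(x_u-x_v)^2$. For a vertex set $T$ and $x\in\mathbb{R}^T$, let
\[
\En_{G,T}(x)=\min\{\En_G(y): y|_T=x\}.
\]
This is the quadratic form of the Schur complement of $G$ onto $T$. The effective resistance satisfies $1/R_G(s,t)=\En_{G,\{s,t\}}(1,0)$. We write $G\approx^T_\alpha G'$ if $e^{-\alpha}\En_{G,T}\le\En_{G',T}\le e^{\alpha}\En_{G,T}$. This relation passes to subsets of $T$, and errors add under composition. Let $G+N$ denote the union of two edge multisets.

\begin{fact}[Decomposability]\label{fact:glue}
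Suppose $G\approx^T_\alpha G'$, $V(N)\subseteq U$, and $U\cap(V(G)\cup V(G'))\subseteq T$. Then $G+N\approx^U_\alpha G'+N$.
\end{fact}
\begin{proof}
We have $\En_{G+N,T\cup U}=\En_{G,T}+\En_N$, and likewise for $G'$.
\end{proof}

We use two basic operations. $\textsc{AddTerminal}(u)$ makes $u$ a terminal. $\textsc{Delete}(e)$ makes both endpoints of $e$ terminals and removes $e$.

\begin{definition}[Reduction]\label{def:reduction}
A \emph{$(k,\rho,\eta)$-reduction} is a randomized data structure of the following kind. Given $m\ge k^2$ and a graph $G$ with at most $m$ edges, it builds in time $mk^{O(1)}$ a graph $H$ with at most $\rho m/k$ edges. It then handles each basic operation on $G$ in time $k^{O(1)}$, by editing an initially empty graph $N$ and issuing basic operations to $H$. Every vertex it uses belongs to $G$ or is new.

Let $T,F$ be the current terminals and deleted edges of $G$, and let $T',F'$ be those of $H$. For every fixed sequence of operations:
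\begin{enumerate}
\item $V(N)\subseteq T\cup T'$ and $T\cap V(H)\subseteq T'$.
\item W.h.p., $G-F\approx^T_\eta (H-F')+N$ at all times.
\item Each operation issues at most $\rho$ operations to $H$ in expectation.
\item Every weight in $H$ or $N$ is within a factor $k^{O(1)}$ of some weight of $G$.
\end{enumerate}
\end{definition}

For the rest of this section, fix $\eta\in(0,1)$ and $\rho\ge\eta^{-1}\log n$, and assume that a $(k,\rho,\eta)$-reduction exists for every $k\in[\rho^2,n]$. Section~\ref{sec:er} proves this with $\rho=(\eta^{-1}\log n)^{O(1)}$.

\subsection{From reductions to a vertex sparsifier}

The operation $\textsc{Insert}(e)$ makes both endpoints of $e$ terminals and adds $e$.

\begin{theorem}\label{thm:dvs}
For $\rho^4\le K\le n^2$ there is $r=\exp(O(\sqrt{\log K\log\rho}))$ with the following property. A graph $G$ with $m$ edges can be preprocessed in time $O((m+1)r)$ into a graph $M$ with at most $m/K+r$ edges. The graph $M$ is then maintained explicitly under \textsc{AddTerminal}, \textsc{Insert} and \textsc{Delete}. For every fixed sequence, each operation takes expected time at most $r$, and w.h.p. $M\approx^T_{O(\eta\log n)}G$ at all times. Every weight of $M$ is within a factor $K^{O(1)}$ of an input weight.
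\end{theorem}

\paragraph{Data Structure.}
Set $k=\exp(\sqrt{\log K\log\rho})$, so that $\rho^2\le k\le n$. Let $m_i=m/k^{i/2}$, and let $L$ be the least index with $m_L\le\max\{m/K,k^2\}$. Then $L\le\lceil2\log K/\log k\rceil$, which gives $\rho^L\le k^3$.

Let $G_0$ be the initial graph. For $i<L$, run an independent reduction on $G_i$ with size bound $m_i$. Call its two graphs $G_{i+1}$ and $N_i$, and pass the operations it issues to level $i+1$. The graph $G_{i+1}$ has at most $\rho m_i/k\le m_{i+1}$ edges.

Inserted edges are kept in a separate graph $I$, after their endpoints have been made terminals of $G_0$. If such an edge is later deleted, it is removed from $I$. Writing $T_i,F_i$ for the terminals and deleted edges of $G_i$, we output
\[
M=I+N_0+\dots+N_{L-1}+(G_L-F_L).
\]

\paragraph{Correctness.}
Once the randomness of the levels before $i$ is fixed, so are $G_i$ and its operation sequence. Hence Definition~\ref{def:reduction} applies at every level.

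Let $M_i=N_i+\dots+N_{L-1}+(G_L-F_L)$. We show $M_i\approx^{T_i}_{(L-i)\eta}G_i-F_i$ by downward induction, the case $i=L$ being trivial. Every vertex of $M_{i+1}$ belongs to $G_{i+1}$ or was created at a later level. By property~1, the set $U=T_i\cup V(N_i)$ therefore meets $V(G_{i+1})\cup V(M_{i+1})$ only in $T_{i+1}$. Fact~\ref{fact:glue} lets us replace $G_{i+1}-F_{i+1}$ by $M_{i+1}$ in property~2, which completes the step. One more use of Fact~\ref{fact:glue} adds $I$. Weights change by a factor $k^{O(L)}=K^{O(1)}$ in total.

\paragraph{Running Time.}
Preprocessing takes time $mk^{O(1)}$. By property~3 and conditioning on earlier levels, one operation causes $O(\rho^i)$ operations at level $i$ in expectation. Its expected time is thus $\rho^Lk^{O(1)}=k^{O(1)}$. Taking $r=k^{O(1)}$ proves Theorem~\ref{thm:dvs}.\qed

\subsection{From the vertex sparsifier to queries}

\begin{theorem}\label{thm:meta}
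Let $K$ and $r$ be as in Theorem~\ref{thm:dvs}. There is a data structure that starts from the empty graph and supports edge insertions, deletions and resistance queries. For every fixed sequence of $O(n^2)$ operations, each operation takes expected time
\[
(Kr)^{O(1)}\,(6r)^{O(\log n/\log K)},
\]
and w.h.p. every answer is correct within a factor $e^{O(\eta\log^2n)}$.
\end{theorem}

\paragraph{Data Structure.}
We define a structure $\cD(m)$ for a graph that never has more than $m$ edges, and use $\cD(n^2)$. If $m\le4Kr$, we store the graph and answer queries by Gaussian elimination.

Otherwise let $b=\lfloor m/(4Kr)\rfloor$. Split the operations into \emph{blocks} of length $b$, except that the first block has uniformly random length in $\{1,\dots,b\}$. Each block begins with a new \emph{run}. To start a run, we apply Theorem~\ref{thm:dvs} to the current graph, initialize a fresh copy of $\cD(4m/K)$ on $M$, and draw a budget uniformly from $[m/K,2m/K]$.

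Updates are given to the sparsifier, and a query $(s,t)$ makes $s$ and $t$ terminals. The resulting changes of $M$, followed by the query if there is one, are passed to $\cD(4m/K)$. If the total time that the sparsifier has spent on the operations of this run reaches the budget, we abandon the run, start a new one, and repeat the current operation. Consequently $M$ never has more than $m/K+r+2m/K\le4m/K$ edges.

\paragraph{Running Time.}
Starting a run, including the recursive initialization, costs $P=O(mr)$. Let $\tau(m)$ bound the expected time of any one operation of $\cD(m)$.

Fix an operation. It begins a new block with probability at most $1/b$. The sparsifier needs expected time at most $2rb\le m/(2K)$ for a whole block. By Markov's inequality, each run finishes the block with probability at least $1/2$, whatever happened before it. So the block has at most two runs in expectation.

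Consider a run of this block that starts no later than our operation. Let $Z$ be the time its sparsifier would spend on the operation if the run were never abandoned. Then $\Ex Z\le2r$. The budget is independent of $Z$, so the run is abandoned during this operation with probability at most $2rK/m$. At most $Z+1$ operations are passed down, and they do not depend on the randomness of the recursive structure. Therefore
\[
\tau(m)\le\frac Pb+2\Big(2r+\frac{2rK}{m}P+(2r+1)\,\tau(4m/K)\Big)\le O(Kr^2)+6r\,\tau(4m/K).
\]
The recursion has depth $d=O(\log n/\log K)$, and the base case costs $(Kr)^{O(1)}$. This gives the claimed time.

\paragraph{Correctness.}
Weights change by a factor $K^{O(d)}=n^{O(1)}$ over the whole recursion, so Theorem~\ref{thm:dvs} applies at each depth. The expected number of sparsifiers built is $n^{O(1)}$, and each receives a sequence independent of its own randomness. Hence w.h.p. all of them are correct. A query passes through at most $d$ of them, with $s$ and $t$ as terminals in each. This proves Theorem~\ref{thm:meta}.\qed

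\section{Fully-Dynamic Effective Resistance}\label{sec:er}

This section proves our main theorem.

\begin{theorem}\label{thm:main}
Let $\eps\in(0,1)$. There is a randomized data structure for an initially empty $n$-vertex graph, with weights in $[n^{-O(1)},n^{O(1)}]$, that supports the following operations:
\begin{enumerate}
\item $\textsc{Insert}(u,v,w)$: add an edge $uv$ of conductance $w$.
\item $\textsc{Delete}(e)$: remove the edge $e$.
\item $\textsc{ER}(s,t)$: return a $(1+\eps)$-approximation of $R_G(s,t)$.
\end{enumerate}
Every operation takes worst-case time $\exp(O(\log^{2/3}n\cdot\log^{1/3}(\eps^{-1}\log n)))$. Against an oblivious adversary, each answer is correct w.h.p.
\end{theorem}

An initial graph is loaded by inserting its edges. By Section~\ref{sec:meta}, the main task is the following lemma.

\begin{lemma}\label{lem:reduction}
For every $\eta\in(0,1)$ there is $\rho=(\eta^{-1}\log n)^{O(1)}$ such that a $(k,\rho,\eta)$-reduction exists for all $k\in[\rho^2,n]$.
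\end{lemma}

It suffices to treat small $\eta$ and to achieve error $O(\eta)$. Fix $G$, $m$ and $k$. With sufficiently large constants, set
\[
\ell=\Theta(k\log n),\qquad D=\Theta(\ell\eta^{-2}\log n),\qquad \Gamma=32Dk\ell,\qquad \nu=\lceil20m/k\rceil .
\]
The first three are $k^{O(1)}$. The construction takes as a parameter a probability distribution $\pi$ on $E(G)$, which we choose in Section~\ref{sec:together}.

\subsection{Schur Complements and Excursions}

For a vertex set $U$, a \emph{$U$-excursion} is a directed walk $\xi=(v_0,e_1,v_1,\dots,e_j,v_j)$ with $j\ge1$, whose ends lie in $U$ and whose interior vertices do not. With $d(v)$ denoting weighted degree, let
\[
\omega(\xi)=\prod_{i=1}^{j}w_{e_i}\Big/\prod_{i=1}^{j-1}d(v_i).
\]

\begin{fact}[\cite{DPPR17}]\label{fact:walks}
$\En_{G,U}(x)=\frac12\sum_\xi\omega(\xi)(x_{v_0}-x_{v_j})^2$, where the sum is over all $U$-excursions.
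\end{fact}

\begin{fact}[Matrix Bernstein inequality~\cite{Tro12}]\label{fact:matrix}
Let $Q$ be a positive semidefinite form in $n^{O(1)}$ variables. Let $Y_i$ be independent random forms with $0\le Y_i\le\frac{\eta^2}{c\log n}Q$ and $\sum_i\Ex Y_i\le Q$, where $c$ is a large constant. Then w.h.p. $|\sum_i(Y_i-\Ex Y_i)|\le\eta Q$.
\end{fact}

\paragraph{Trials.}
Order the edges by weight, breaking ties arbitrarily. The \emph{source} of an excursion is the arc (directed edge) on which it first traverses its lightest edge.

A \emph{trial} $\sigma$ with source $e=(u,v)$ consists of two independent random walks in $G$, from $u$ and from $v$. Both are killed when about to use an edge lighter than $e$. The walk from $u$ is also killed when about to use $e$ itself. Suppose both reach $U$ alive, possibly at time zero. Then the reversed first walk, the arc $e$ and the second walk form a $U$-excursion with source $e$. Each such excursion $\xi$ arises with probability $\omega(\xi)/w_e$.

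A \emph{family} consists of $D$ independent trials per arc. A trial with source $e$ has weight $w_\sigma=w_e/(2D)$, and we define $w_\xi$ in the same way from the source of $\xi$. The expected number of trials of a family that produce $\xi$ is
\[
h(\xi)=\frac{\omega(\xi)}{2w_\xi}.
\]
Both $h(\xi)$ and $w_\xi$ are unchanged when $\xi$ is reversed.

\paragraph{Records.}
Let $C$ contain every vertex with more than $k$ incident edges. The \emph{record} of a walk with respect to $C$ lists its distinct vertices in order of first visit. It ends when a vertex of $C$ is listed, when $\ell$ vertices are listed, or when the walk is killed or can reach no new vertex.

A record can be sampled exactly in time $k^{O(1)}$. Indeed, the law of the next new vertex, or of killing, is an absorption distribution of a Markov chain on the listed vertices, and Gaussian elimination computes it.

For $U\supseteq C$, the \emph{pivots} of a trial are the first vertices of $U$ in its two records. If both exist, the trial \emph{gives} an edge of weight $w_\sigma$ between them. This happens exactly when it produces a \emph{short} $U$-excursion, meaning that each of the two walks has at most $\ell$ distinct vertices. Loops given by trials are discarded.

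\subsection{Initializing the Core}

The \emph{core} $C$ is the union of three sets:
\begin{enumerate}
\item[(a)] the vertices with more than $k$ incident edges;
\item[(b)] the vertices that occur in more than $Dk\ell$ records of an independent pilot family, recorded with respect to the set in (a);
\item[(c)] the endpoints of a random set $F_0$, which contains each edge $e$ independently with probability $\min\{1,(1+m\pi(e))/k\}$.
\end{enumerate}
The first two sets have at most $2m/k$ and $4m/k$ vertices. W.h.p. $|F_0|\le4m/k$, so $|C|\le\nu$.

From now on we ignore trials and excursions whose source lies in $F_0$. These are just the single edges of $F_0$. Having fixed $C$, we draw two independent families $\cA$ and $\cB$, recorded with respect to $C$. For each $u\notin C$ we also record one independent walk from $u$ that is never killed. If its record ends in $C$, that vertex is the \emph{anchor} $a_u$. Otherwise $a_u$ is undefined.

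For a $C$-excursion $\xi$, let $\partial\xi$ consist of its source edge and all edges incident to its interior vertices. Call $\xi$ \emph{typical} if it is short and $\pi(\partial\xi)\le\beta$, where $\beta=\Theta(k\log n/m)$ with a large constant.

\begin{lemma}\label{lem:core}
For any prescribed constant $c$, the following hold.
\begin{enumerate}
\item W.h.p., each $u\notin C$ occurs in at most $\Gamma/4$ records of $\cA\cup\cB$.
\item W.h.p. over $C$, a random walk from any given vertex visits $\ell$ distinct vertices before meeting $C$ with probability at most $n^{-c}$.
\item $\Ex\sum_{\xi\text{ atypical}}h(\xi)\le n^{-c}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Records with respect to $C$ are distributed as prefixes of pilot records. If the expected number of pilot records containing $u$ exceeds $2Dk\ell$, then $u\in C$ w.h.p. by a Chernoff bound. Otherwise $u$ occurs w.h.p. in at most $4Dk\ell$ records of each of $\cA$ and $\cB$. This proves the first claim.

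For the other claims, expose the unstopped walks first. They are independent of $F_0$. The first $\ell$ distinct vertices of a walk have at least $\ell-1$ incident edges, so they avoid $C$ with probability at most $e^{-(\ell-1)/k}$. With Markov's inequality this gives the second claim. It also bounds the contribution of excursions that are not short.

Suppose now that a trial produces $\xi$ with $\pi(\partial\xi)>\beta$. Its source has measure at most $\beta/3$, since heavier edges always belong to $F_0$. So for one of its two walks, the shortest prefix whose incident edges have measure above $\beta/3$ avoids $C$. This has probability at most $2e^{-m\beta/(3k)}$. Summing over the at most $2mD$ trials gives the third claim.
\end{proof}

At any time let $U=C\cup T$. Define a graph $W$ on $U$ from the trials whose source is not in $F$. It contains the edges given by trials of $\cA$ with both pivots in $C$, and those given by trials of $\cB$ with at least one pivot outside $C$.

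\begin{lemma}\label{lem:W}
W.h.p., $W\approx^U_{O(\eta)}G-F_0-F$ at all times.
\end{lemma}
\begin{proof}
Fix a time and condition on $C$. Then $U$ and $F$ are fixed and independent of $\cA$ and $\cB$. Let $Q=\En_{G-F_0-F,U}$. Edges of $F_0\cup F$ have both ends in $U$. So the $U$-excursions of $G-F_0-F$ are those of $G$ other than these single edges, and they have the same values $\omega$.

An excursion with ends $a,b$, source $e$ and $j$ distinct vertices contains an $a$--$b$ path of fewer than $j$ edges, each of weight at least $w_e$. By Cauchy--Schwarz,
\begin{equation}\label{eq:path}
w_e(x_a-x_b)^2\le j\,Q(x).
\end{equation}
Thus each trial contributes at most $(\ell/D)Q$ to $\En_W$.

Each short excursion is counted by exactly one of the two families. By Fact~\ref{fact:walks}, $\Ex\,\En_W$ is therefore $Q$ minus the contribution of the excursions that are not short. That contribution is at most $4m^2n^{-c}Q\le\eta Q$, by Lemma~\ref{lem:core}(2) and \eqref{eq:path} with $j\le2m$. Now apply Fact~\ref{fact:matrix} and a union bound over the $O(m)$ states.
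\end{proof}

Let $W_0$ be the initial graph $W$. An edge of $W_0$ \emph{dies} when its source is deleted or a vertex outside $C$ in its records becomes a terminal. The live edges of $W_0$ are exactly the edges of $W$ that come from $\cA$.

\subsection{Clusters}

An unweighted graph, possibly with loops, is a \emph{$\phi$-expander} if every cut has at least $\phi$ times as many edges as the smaller of the volumes of its two sides. We use two known results.

\begin{theorem}[\cite{SW19}]\label{thm:SW}
Given a graph with $m'$ edges and $\phi\in(0,1)$, one can find w.h.p., in time $\Otil(m'/\phi)$, a vertex partition whose parts induce $\phi$-expanders and which cuts $O(\phi m'\log^3m')$ edges.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{MPS25}}]\label{thm:MPS}
Consider a $\phi$-expander with $m'$ edges that undergoes up to $\tilde\Omega(\phi m')$ edge deletions. A deterministic algorithm processes each deletion in time $\Otil(\phi^{-2})$ and prunes $\Otil(\phi^{-2})$ further vertices, so that the unpruned vertices always induce an $\tilde\Omega(\phi)$-expander.
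\end{theorem}

Fix $\phi=\Theta(1/\log^3n)$ with a small constant. Appendix~\ref{app:release} derives the following form of pruning.

\begin{lemma}\label{lem:release}
There is $\gamma=\log^{O(1)}n$ with the following property. Let $X$ be a $\phi$-expander with $\Delta$ loops at each vertex. After near-linear preprocessing, a deterministic algorithm handles each deletion of a non-loop edge in time $O(\gamma)$ and marks at most $\gamma$ edges or loops as \emph{released}. Every deleted edge is released. If $X^\circ$ is the set of vertices that still have an unreleased edge or loop, then for all $x$,
\[
\sum_{ab\text{ undeleted}}(x_a-x_b)^2\ \ge\ \frac{\Delta}{\gamma}\,\min_y\sum_{b\in X^\circ}(x_b-y)^2 .
\]
\end{lemma}

\paragraph{Layers.}
Split $W_0$ into $O(\log n)$ classes, each with weights in a range $[w,2w)$. Let $E'$ be one class, viewed as an unweighted graph on $C$. While $|E'|>2\gamma\nu$, do the following.
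\begin{enumerate}
\item Add $\Delta=\lceil|E'|/\nu\rceil$ loops to each vertex of $C$. The graph now has at most $3|E'|$ edges.
\item Apply Theorem~\ref{thm:SW}, cutting at most $|E'|/2$ edges.
\item Call each part $X$ a \emph{cluster}. It \emph{owns} the edges of $E'$ inside it, and has \emph{strength} $s_X=w\Delta/\gamma$. Each owned edge has \emph{mass} $\mu_X=2\gamma/\Delta\le1$.
\item Replace $E'$ by the set of cut edges.
\end{enumerate}
Edges left at the end are \emph{loose} and have mass $1$.

This produces $O(\log^2n)$ partitions of $C$, and the total mass is $O(\gamma\nu\log^2n)$. Also $\Delta=O(Dk)$, and $w_\sigma\le\mu_Xs_X$ for every edge $\sigma$ owned by $X$.

We run Lemma~\ref{lem:release} on each cluster, deleting owned edges when they die. Different clusters own disjoint sets of edges, so at all times
\begin{equation}\label{eq:poincare}
\sum_X s_X\min_y\sum_{b\in X^\circ}(x_b-y)^2\le\En_W(x).
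\end{equation}

For distinct $a,b\in C$, let $s(a,b)$ be the largest strength of a cluster containing both, or $0$ if there is none. Set $s(a,a)=\infty$, and $s(a_u,b)=0$ if $a_u$ is undefined. Define
\[
\cost(w;a,b)=\min\{1,\,w/s(a,b)\}.
\]
For a $C$-excursion $\xi$ with ends $a,b$, write $\cost(\xi)=\cost(w_\xi;a,b)$. Although the clusters were fitted to $\cA$, they also cover the underlying distribution of excursions.

\begin{lemma}\label{lem:general}
W.h.p., $\sum_{\xi\text{ short}}h(\xi)\cost(\xi)\le\nu\log^{O(1)}n$.
\end{lemma}
\begin{proof}
Condition on $C$. The function $s$ is determined by $O(\log^2n)$ partitions of $C$, each with one of $n^{O(1)}$ strengths. So there are $\exp(O(\nu\log^3n))$ candidates for it.

For a fixed candidate, let $Y$ be the total cost of the edges of $W_0$. It is a sum of independent variables in $[0,1]$, with mean $\bar Y=\sum_{\xi\text{ short}}h(\xi)\cost(\xi)$. Hence $\Pr[Y\le\bar Y/2]\le e^{-\bar Y/8}$. By a union bound, w.h.p. $\bar Y\le2Y+O(\nu\log^3n)$ for all candidates. For the actual clusters, the cost of an edge is at most its mass, so $Y=O(\gamma\nu\log^2n)$.
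\end{proof}

\subsection{The Data Structure}

\paragraph{The graph $H$.}
It consists of
\begin{itemize}
\item the edges of $F_0$ and the loose edges;
\item for each cluster $X$, a new \emph{center} $z_X$, joined to every $b\in X$ by a \emph{star edge} of weight $\eta s_X$;
\item each edge $\sigma$ owned by a cluster $X$, kept independently with probability $p_X=\min\{1,c\,\eta^{-2}\mu_X\log n\}$ for a large constant $c$, and given weight $w_\sigma/p_X$.
\end{itemize}
By the bound on the total mass, $H$ has $\nu(\eta^{-1}\log n)^{O(1)}$ edges w.h.p.

\paragraph{Open and closed vertices.}
Every $b\in C$ starts \emph{closed}, with an \emph{account} equal to $0$ and an independent threshold uniform in $(0,\eta^3)$. We \emph{open} $b$ as soon as it becomes a terminal, or a vertex with anchor $b$ becomes a terminal, or its account reaches its threshold. Accounts continue to be charged after opening.

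While $b$ is closed, an edge of $N$ that ought to end at $b$ is attached to the center of a cluster containing $b$, as specified below. We say it is \emph{shifted} at $b$. To open $b$, we issue $\textsc{AddTerminal}(b)$ to $H$, delete from $H$ all star edges at $b$, and undo all shifts at $b$. This makes the centers of all clusters containing $b$ terminals of $H$.

\paragraph{Representing $W$.}
Each edge of $W$ is of one of five types.
\begin{enumerate}
\item \emph{A live loose edge} is in $H$. It is deleted from $H$ when it dies.
\item \emph{An unreleased edge owned by $X$} is represented by the random sample in $H$. When an edge is released, we delete it from $H$ if it was kept. Every released edge or loop of $X$ charges $\mu_X$ to each of its endpoints.
\item \emph{A live, released edge owned by $X$} is in $N$, with each closed endpoint shifted to $z_X$. If both endpoints are closed it becomes a loop, and is left out of $N$ until one of them opens.
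\item \emph{An edge with both ends in $T\setminus C$} is in $N$ unchanged.
\item \emph{A spoke}, meaning an edge $\sigma=ub$ with $u\in T\setminus C$ and $b\in C$, is in $N$. When it appears, it charges $\cost(w_\sigma;a_u,b)+1/\Gamma$ to $b$. If $b$ is still closed, then $b\neq a_u$ and the cost is below $1$. So some cluster $X$ contains $a_u$ and $b$ and has $s_X=s(a_u,b)$. We shift the spoke from $b$ to $z_X$.
\end{enumerate}

\paragraph{Handling Operations.}
For $\textsc{AddTerminal}(u)$ with $u\in C$, we open $u$. For a new terminal $u\notin C$, we open $a_u$ if it is defined, scan the records containing $u$, and update the affected edges of $W$ by the rules above. For $\textsc{Delete}(e)$, we first add both endpoints as terminals. Then we delete $e$ from $H$ if $e\in F_0$, and otherwise discard the trials with source $e$ and update $W$ in the same way.

\begin{lemma}\label{lem:correct}
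For any $\pi$, this structure meets the time bounds of Definition~\ref{def:reduction} and has properties 1, 2 and 4, with error $O(\eta)$.
\end{lemma}
\begin{proof}
Let $b$ be closed and let $X$ be a cluster containing $b$. The account of $b$ is below $\eta^3$, which has three consequences.
\begin{enumerate}
\item[(i)] $b\in X^\circ$. Otherwise its $\Delta$ loops would have charged it $\Delta\mu_X\ge1$.
\item[(ii)] The edges shifted from $b$ to $z_X$ have total weight at most $\eta^3s_X$, because each such edge $\sigma$ charged $b$ at least $w_\sigma/s_X$.
\item[(iii)] At most $k^{O(1)}$ edges are shifted at $b$, because every charge is at least $k^{-O(1)}$.
\end{enumerate}

\emph{Time.} Initialization takes time $mk^{O(1)}$. By Lemma~\ref{lem:core}(1), an operation affects $k^{O(1)}$ trials. It therefore causes $k^{O(1)}$ releases, charges and openings. By (iii), each opening takes time $k^{O(1)}$.

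\emph{Properties 1 and 4.} Terminals in $C$ are open, and open vertices lie in $T'$. An edge of $N$ ends at a center $z_X$ only if $X$ contains an open vertex: the other endpoint for type~3, or the anchor for type~5. Then $z_X\in T'$. Property~4 follows from $D,\Delta,1/p_X\le k^{O(1)}$.

\emph{Property 2.} Let $S$ consist of the star edges at closed vertices. By (i) and \eqref{eq:poincare}, the best choice of potentials at the centers gives $\En_S\le\eta\,\En_W$. Hence $W+S\approx^U_\eta W$.

Let $W'$ be $W$ with all current shifts applied. If the two ends of an edge move by $\delta_1$ and $\delta_2$ in potential, its potential difference $\alpha$ changes according to
\[
\big|(\alpha+\delta_1+\delta_2)^2-\alpha^2\big|\le\eta\alpha^2+\tfrac4\eta(\delta_1^2+\delta_2^2).
\]
Summing over edges and using (ii), for all potentials on $U$ and the centers we get
\[
|\En_{W'}-\En_W|\le\eta\,\En_W+\frac4\eta\sum_X\ \sum_{b\in X\text{ closed}}\eta^3s_X(x_b-x_{z_X})^2=\eta\,\En_W+4\eta\,\En_S.
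\]

An unreleased edge $\sigma=ab$ owned by $X$ has both ends in $X^\circ$. So \eqref{eq:poincare} gives $w_\sigma(x_a-x_b)^2\le2\mu_X\En_W(x)$. The set of unreleased edges is independent of the coins used to sample $H$. Apply Fact~\ref{fact:matrix} to those with $p_X<1$. W.h.p., replacing the unreleased edges by their sample changes the energy by at most $\eta\,\En_W$.

The graph $(H-F')+N$ is exactly $W'+S+(F_0\setminus F)$ after this replacement. Therefore
\[
(H-F')+N\ \approx^U_{O(\eta)}\ W+(F_0\setminus F).
\]
Lemma~\ref{lem:W} and Fact~\ref{fact:glue} show that the right side approximates $G-F$ on $U\supseteq T$.
\end{proof}

\subsection{Bounding the Interface}

We bound the number of issued operations by a quantity that is known at initialization. For $u\notin C$, let
\[
\chi(u)=\sum_\sigma\cost(w_\sigma;a_u,b_\sigma),
\]
where $\sigma$ ranges over the trials of $\cB$ whose pivots with respect to $C\cup\{u\}$ are $u$ and a vertex $b_\sigma\in C$.

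The \emph{load} $\lambda(u)$ is $\chi(u)$ plus the mass of the edges of $W_0$ whose records contain $u$. For $e=uv\notin F_0$, the load $\lambda(e)$ is $\lambda(u)+\lambda(v)$ plus the mass of the edges of $W_0$ whose source is an arc of $e$. Vertices of $C$ and edges of $F_0$ have load $0$, and all loads are $0$ if the construction was stopped.

By Lemma~\ref{lem:core}(1), $\lambda(e)\le\Gamma$. All loads can be computed in time $mk^{O(1)}$. Moreover $\lambda(u)\le\lambda(e)$ for every edge $e$ at $u$, since $u\notin C$ implies $e\notin F_0$.

\begin{lemma}\label{lem:issued}
An operation on a vertex or edge of load $\lambda$ issues at most $(1+\lambda)(\eta^{-1}\log n)^{O(1)}$ operations to $H$, in expectation over the thresholds and the coins used to sample $H$.
\end{lemma}
\begin{proof}
The edges that die have total mass at most $\lambda$. A loose edge has mass $1$ and causes one deletion. A death in a cluster $X$ releases at most $\gamma$ edges or loops. This causes at most $\gamma p_X=O(\gamma\eta^{-2}\mu_X\log n)$ deletions in expectation, and charges of at most $2\gamma\mu_X$.

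A spoke $ub$ can appear only at the moment $u$ becomes a terminal. Its pivots with respect to the smaller set $C\cup\{u\}$ are then also $u$ and $b$. So the spokes of $u$ charge at most $\chi(u)+1$ in total.

The charges thus sum to $O(\gamma\lambda+1)$, and they do not depend on the thresholds. A charge $q$ crosses a given threshold with probability at most $q/\eta^3$. At most two further vertices are opened as terminals or anchors. Each opening issues $O(\log^2n)$ operations.
\end{proof}

\begin{lemma}\label{lem:load}
There is $\Lambda=\log^{O(1)}n$ such that $\Ex\sum_e\pi(e)\lambda(e)\le\Lambda$ for every $\pi$.
\end{lemma}
\begin{proof}
Loads are at most $\Gamma=n^{O(1)}$, so the failure events of earlier lemmas contribute $o(1)$. We bound the masses and the terms $\chi$ separately.

An edge of $W_0$ that comes from an excursion $\xi$ adds its mass to $\lambda(e)$ only if $e\in\partial\xi$, and at most three times. Typical excursions therefore contribute $O(\beta)$ times the total mass, which is $\beta\nu\log^{O(1)}n=\log^{O(1)}n$. Atypical ones contribute $o(1)$ in expectation by Lemma~\ref{lem:core}(3).

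Now condition on $C$ and $\cA$. This fixes the clusters and leaves $\cB$ and the anchors independent. Fix $u\notin C$. Let $\xi$ range over the $(C\cup\{u\})$-excursions that start at a vertex $b_\xi\in C$ and end at $u$. Counting both directions, and dropping the requirement of being short,
\[
\Ex[\chi(u)\mid a_u]\le2\sum_\xi h(\xi)\cost(w_\xi;a_u,b_\xi)=\sum_\xi\omega(\xi)\min\Big\{\frac1{w_\xi},\frac1{s(a_u,b_\xi)}\Big\}.
\]
If the sum is nonempty, the anchor walk $\zeta$ from $u$ reaches $C$ almost surely. By Lemma~\ref{lem:core}(2), its endpoint is $a_u$ except with negligible probability.

The concatenation $\xi\zeta$ is a $C$-excursion through $u$, with ends $b_\xi$ and the endpoint of $\zeta$. It satisfies
\[
\omega(\xi\zeta)=\omega(\xi)\Pr[\zeta]\qquad\text{and}\qquad w_{\xi\zeta}\le w_\xi .
\]
Every $C$-excursion through $u$ arises in exactly one way, by cutting it at its first visit to $u$. Averaging over $\zeta$ gives
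\[
\Ex\,\chi(u)\le2\sum_{\xi'\text{ through }u}h(\xi')\cost(\xi')+o(1),
\]
where $\xi'$ ranges over $C$-excursions. An edge has two endpoints, so
\[
\sum_e\pi(e)\sum_{u\in e\setminus C}\Ex\,\chi(u)\le4\sum_{\xi'}h(\xi')\cost(\xi')\,\pi(\partial\xi')+o(1).
\]
By Lemma~\ref{lem:general}, typical excursions contribute at most $4\beta\nu\log^{O(1)}n=\log^{O(1)}n$. Atypical ones again contribute $o(1)$ in expectation over $C$.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Let $J=\lceil\Gamma\log_2m\rceil$, and set $y_1(e)=1$ for all $e$. For $j=1,\dots,J$, run the construction with fresh randomness and with $\pi$ proportional to $y_j$. Compute its loads $\lambda_j$, and set
\[
y_{j+1}(e)=y_j(e)\big(1+\lambda_j(e)/\Gamma\big).
\]
Keep one of the $J$ structures, chosen uniformly at random. Only then draw its thresholds and its sample of owned edges. The total time is $mk^{O(1)}$. Lemma~\ref{lem:correct} and a union bound over $j$ give everything in Definition~\ref{def:reduction} except property~3.

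Lemma~\ref{lem:load}, applied conditionally on the earlier rounds, yields
\[
\Ex\sum_ey_{J+1}(e)\le m(1+\Lambda/\Gamma)^J .
\]
Since $2^t\le1+t$ on $[0,1]$, we have $\sum_j\lambda_j(e)/\Gamma\le\log_2y_{J+1}(e)$. Jensen's inequality now shows that every edge satisfies
\[
\Ex\Big[\frac1J\sum_{j=1}^J\lambda_j(e)\Big]\le\frac{\Gamma\log_2m}{J}+2\Lambda\le1+2\Lambda .
\]
So each fixed edge has expected load at most $1+2\Lambda$ in the structure we keep. The same holds for each vertex, by comparison with a fixed incident edge. Lemma~\ref{lem:issued} gives property~3 with $\rho=(\eta^{-1}\log n)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\eta=\eps/\log^3n$, and take $\rho=(\eps^{-1}\log n)^{O(1)}$ from Lemma~\ref{lem:reduction}. If $\rho>n^{1/8}$, the claimed time exceeds $n^3$ for a suitable constant, and Gaussian elimination suffices.

Otherwise define $K$ by $\log K=\log^{2/3}n\cdot\log^{1/3}\rho$, so that $\rho^4\le K\le n$. Theorem~\ref{thm:meta} gives accuracy $1+\eps$ and expected time $\tau$ for each operation, where
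\[
\log\tau=O\Big(\log K+\frac{\log n}{\log K}\sqrt{\log K\log\rho}\Big)=O\big(\log^{2/3}n\cdot\log^{1/3}\rho\big).
\]

To obtain a worst-case bound, we argue as in~\cite{BFH19}. Run $\Theta(\log n)$ independent copies, each with its own queue of operations. Give every copy $A=c\,\tau\log n$ steps per operation, for a large constant $c$.

Suppose a copy is behind at the end of an operation. Then for some $j$, the last $j$ operations require more than $jA$ steps in total. Rounding $j$ up to a power of two $j'$, the last $j'$ operations (or all of them, if there are fewer) require more than $j'A/2$ steps. By Markov's inequality, this has probability at most $2\tau/A$ for each of the $O(\log n)$ values of $j'$. So a copy is behind with probability at most $1/2$. W.h.p. some copy has finished the current query, and w.h.p. all copies are correct. We return the answer of any copy that has finished.

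This handles $O(n^2)$ operations. For longer sequences, start a new empty instance every $n^2$ operations. Copy one existing edge into it per operation, and forward to it the updates that concern new or already copied edges. After $n^2$ operations it holds the current graph and takes over. Each instance sees $O(n^2)$ operations, and at most two are active at a time.
\end{proof}

The bound $n^\delta(\eps^{-1}\log n)^{O(1/\delta^2)}$ stated in the introduction follows from $a^{2/3}b^{1/3}\le\delta a+b/\delta^2$.

\begin{corollary}\label{cor:sparsifier}
Let $\eps\in(0,1)$. There is $r=\exp(O(\sqrt{\log n\cdot\log(\eps^{-1}\log n)}))$ such that, after $O((m+1)r)$ preprocessing time, one can maintain a graph $M$ with $M\approx^T_\eps G$ w.h.p. under any fixed sequence of \textsc{AddTerminal}, \textsc{Insert} and \textsc{Delete} operations. Each operation takes expected time at most $r$. After $t$ operations, $M$ has $O((t+1)r)$ edges in expectation.
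\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:reduction} and Theorem~\ref{thm:dvs} with $\eta=\eps/\log^2n$ and $K=n^2$. If $\rho^4>n^2$, take $M=G$ instead.
\end{proof}

\subsection{Effective Resistance Against an Adaptive Adversary}

Beimel et al.~\cite[Section 3]{BKMNSS22} prove the following for dynamic estimation problems with polynomially bounded values. Suppose an algorithm for an oblivious adversary initializes and handles $q$ updates in total time $t_{\rm total}$, and has query time $t_{\rm query}$. Then, losing a factor $1+\eps$ for constant $\eps$, one can handle $q$ steps of an adaptive adversary w.h.p. in time $\Otil(\sqrt q\,t_{\rm total}+q\,t_{\rm query})$.

\begin{corollary}\label{cor:adaptive}
For constant $\eps>0$, on graphs with at most $m$ edges, all-pairs effective resistances can be $(1+\eps)$-approximated against an adaptive adversary in amortized time $m^{1/2}n^{o(1)}$ per operation, over any sequence of at least $m$ operations.
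\end{corollary}
\begin{proof}
Treat the queried pair as part of the input and estimate $1/R_G(s,t)$. Restart every $q=m$ operations. Theorem~\ref{thm:main} gives $t_{\rm total}=mn^{o(1)}$ and $t_{\rm query}=n^{o(1)}$.
\end{proof}

This improves on the bound $n^{3/4+o(1)}$ of~\cite{BKMNSS22} whenever $m\le n^{3/2-\Omega(1)}$.

\section{Implications on Hardness}

Theorem~\ref{thm:main} rules out a polynomial lower bound against oblivious adversaries for any $\eps=n^{-o(1)}$. For smaller $\eps$, the approach of~\cite{GHP18} does give one.

We use the following consequence of the OMv conjecture~\cite{HKNS15}. After polynomial preprocessing of a matrix $B\in\{0,1\}^{q\times q}$, no algorithm can decide whether $u^\top Bv>0$ for $q$ online pairs of Boolean vectors in total time $q^{3-\Omega(1)}$, with error probability at most $1/3$.

\begin{proposition}\label{prop:hard}
Assume the OMv conjecture, and let $\delta\in(0,1]$ be a constant. No algorithm with polynomial preprocessing maintains $(1+n^{-\delta})$-approximate effective resistances w.h.p. in amortized time $O(n^{\delta/20})$ per operation, even against an oblivious adversary.
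\end{proposition}
\begin{proof}
Take vertices $s,t,a_1,\dots,a_q,b_1,\dots,b_q$. Add unit edges $sa_i$ when $u_i=1$, $a_ib_j$ when $B_{ij}=1$, and $b_jt$ when $v_j=1$. Let $A$ be the adjacency matrix of this bipartite graph, so $\|A\|\le2q$. Join each of these vertices to a further vertex $g$, by an edge that raises its weighted degree to $q^3$.

The Laplacian grounded at $g$ is $q^3I-A$. Hence
\[
\tfrac12\big(R(s,g)+R(t,g)-R(s,t)\big)=\sum_{j\ge0}\frac{(A^j)_{st}}{q^{3j+3}}=\frac{u^\top Bv}{q^{12}}+O(q^{-13}).
\]
All three resistances are $O(q^{-3})$, so relative accuracy $q^{-10}$ decides whether $u^\top Bv>0$.

Pad the graph with isolated vertices to $n=\lceil q^{10/\delta}\rceil$. Each pair $(u,v)$ needs $O(q)$ updates and three queries. The total time would be $O(q^2n^{\delta/20})=O(q^{5/2})$, a contradiction.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:release}}\label{app:release}

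Replace each vertex $b$ of $X$ by a \emph{cloud}, with one node for each edge or loop at $b$. Connect the cloud by a bounded-degree graph of constant edge expansion. Let each non-loop edge of $X$ join its two nodes. The resulting graph $\hat X$ has bounded degree.

We claim that $\hat X$ is an $\Omega(\phi)$-expander. Take a cut with $t$ edges, and move the minority nodes of each cloud to the majority side. This moves $O(t)$ nodes and yields a cut of $X$ with $O(t)$ edges. One side of that cut has $O(t/\phi)$ nodes, and so does one side of the original cut.

Run Theorem~\ref{thm:MPS} on $\hat X$. Regard a node that has no remaining edge as pruned too. Each deletion still prunes only $\log^{O(1)}n$ nodes. On each deletion, we release the following, as far as unreleased items remain:
\begin{enumerate}
\item the deleted edge;
\item two edges or loops at $b$ for every newly pruned node of $b$;
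\item $\log^{O(1)}n$ arbitrary edges or loops, enough that everything is released before the deletion limit of Theorem~\ref{thm:MPS} is exceeded.
\end{enumerate}
A similar way of removing edges ahead of the pruning appears in~\cite{MPY26}. Once everything is released, $X^\circ=\emptyset$ and we stop.

If $b\in X^\circ$, the second rule shows that fewer than half of its nodes are pruned. So at least $\Delta/2$ of them remain, each with positive degree. Give every node of $b$ the value $x_b$. Edges inside clouds then have no energy, and all other remaining edges are undeleted edges of $X$. Cheeger's inequality for the remaining $\tilde\Omega(\phi)$-expander gives
\[
\sum_{ab\text{ undeleted}}(x_a-x_b)^2\ge\tilde\Omega(\phi^2)\,\min_y\sum_{b\in X^\circ}\frac\Delta2\,(x_b-y)^2 .
\]
Taking $\gamma$ to be a large enough power of $\log n$ completes the proof.\qed

\end{document}
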